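\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{natbib}
\usepackage[margin=1.15in]{geometry}

\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathscr C}
\newcommand{\cE}{\mathcal E}
\newcommand{\md}{\mathsf d}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\title[Global Stability in the Aiyagari Model]{Global Stability of the Wealth Distribution in the Aiyagari Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the evolution of wealth in the Aiyagari economy when prices adjust along the way. Households have logarithmic utility, face {\sc iid} labor income risk and cannot borrow. Technology is Cobb--Douglas with any positive rate of depreciation. We prove that (a) every perfect foresight equilibrium converges to the stationary equilibrium, from every initial wealth distribution with finite positive mean, (b) convergence is geometric, at a rate that depends only on primitives, and (c) the equilibrium is unique, and recursive in the wealth distribution, whenever initial capital is at least the modified golden rule level or depreciation is full. The discount factor, the size of income risk and the distance from the steady state are unrestricted. The proofs rest on a maximum principle for the cumulated present value of wages.
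\end{abstract}

\maketitle

\section{Introduction}

Much of what economists say about wealth inequality comes from the model of \citet{aiyagari} and its descendants. The stationary equilibrium is computed and read as the long run of the economy. Changes in policy are evaluated along a transition that is assumed to be unique and to end at that equilibrium. Both practices presume that the wealth distribution converges.

When prices are exogenous, convergence is well understood. \citet{mst} establish geometric ergodicity of wealth in a very general income fluctuation problem, and \citet{kms} characterize stability for monotone Markov models. In general equilibrium, however, the distribution determines prices, and expected prices determine how the distribution moves. Whether this system converges has been unsettled since \citet{huggett} studied its dynamics. \citet{pde} list the time-dependent version of the model among the open problems of the field. \citet{walsh} observes that little is known about stability or determinacy, or about equilibria far from a steady state.

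One difficulty is that the usual turnpike arguments are unavailable. With incomplete markets the equilibrium does not solve a planning problem, so there is no value function to serve as a Lyapunov function. Nor are aggregate dynamics monotone, even near the steady state \citep{huggett}.

A second difficulty is that the natural comparison principle fails. With logarithmic utility and no risk, a rise in the present value of wages at one date raises spending at every date. With uninsurable risk it need not. Households save less in anticipation of the rise, and those who turn out to be unlucky then spend less.

A third is that the answer cannot be positive for all primitives. \citet{walsh} proves that the model can have three steady states when risk aversion is high and income is persistent.

In this paper we prove global stability for logarithmic utility and {\sc iid} income shocks. Every equilibrium, from every initial distribution, converges geometrically to the stationary equilibrium (Theorem~\ref{t:stab}). In particular, there are no equilibrium cycles and no long-run effects of initial inequality. We also prove that the equilibrium path is unique when initial capital is at least the modified golden rule level (Theorem~\ref{t:uniq}). The set of such initial distributions is invariant, contains a neighborhood of the steady state, and is reached by every equilibrium in finite time. Nothing is assumed to be small. To our knowledge, this is the first global convergence theorem for the Aiyagari model.

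The proof compares \emph{cumulated} present values of wages, and it has three parts. First, moving wages to an earlier date raises cumulated consumption, provided that the present value of wages never shrinks by more than the discount factor in one period. Second, this proviso eventually holds in every equilibrium. Third, firms respond to the timing of wages in the opposite direction to households. Together these facts give a maximum principle for the difference between two equilibria.

Our study is most closely related to \citet{huggett}, who shows that steady state capital exceeds the modified golden rule level and that capital rises when it is far below a steady state. Our bounds on capital use the aggregated Euler inequality in the same spirit. Existence of equilibrium paths is due to \citet{miao} and \citet{cao}. Stationary equilibria exist by \citet{acikgoz}, and are unique for risk aversion at most one by \citet{light} and, in continuous time, \citet{achdou}. None of these papers proves convergence.

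On uniqueness of transitions, \citet{ndiaye} treats a continuous-time bond economy conditional on a gross substitutes property, which is proved in special cases and otherwise checked numerically. \citet{proehl} studies existence and uniqueness of recursive equilibria using monotone operators; see \citet{wy} for computed examples of multiplicity. \citet{ars} give a test for local determinacy of linearized models. Convergence theorems for economies without uninsurable risk include \citet{bewley} and \citet{bf}.

We borrow several tools. Time iteration comes from \citet{coleman} and \citet{ls}. Concavity of consumption goes back to \citet{ck}, and we obtain it from Minkowski's inequality as \citet{mst} do. The coefficients in Lemma~\ref{l:row} form a row of the sequence-space Jacobian of \citet{abrs}. Comparing equilibria at the date where they differ most is familiar from gross substitutes economies \citep{klmw}. Barriers and decay of oscillation are standard devices for elliptic equations \citep{gt}.

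Section~\ref{s:model} sets out the economy. Section~\ref{s:main} states the main results, and Section~\ref{s:mp} presents the maximum principle behind them. Section~\ref{s:app} gives applications and Section~\ref{s:c} concludes. Proofs are in the appendix.

\section{The Economy and Existence Results}
\label{s:model}

This section defines equilibrium and records that equilibria exist.

\subsection{Problem Statement}

There is a unit mass of households. Given prices $\{R_t, w_t\}$, each solves
\begin{equation}
\label{eq:hh}
    \max \, \EE \sum_{t=0}^\infty \beta^t \log c_t
    \quad \text{s.t.} \quad
    c_t + k_{t+1} = R_t k_t + w_t e_t, \quad k_{t+1} \geq 0 .
\end{equation}
Here $\beta \in (0,1)$ and $e_t$ is the labor endowment. Initial capital $k_0 \geq 0$ is independent of $\{e_t\}$ and has distribution $\mu_0$, with mean $K_0 \in (0,\infty)$. Choices at $t$ depend on $(k_0, e_0, \dots, e_t)$.\footnote{To avoid restricting prices in advance, we call $\{c_t\}$ optimal if $\limsup_T \EE \sum_{t \leq T} \beta^t (\log \tilde c_t - \log c_t) \leq 0$ for every feasible $\{\tilde c_t\}$. This is the usual notion when lifetime utility is finite, as it is in every equilibrium.} As usual, cross-sectional averages are identified with expectations.

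Output, including undepreciated capital, is
\[
    f(K) = K^\alpha + (1-\delta) K, \qquad \alpha \in (0,1), \quad \delta \in (0,1],
\]
and the wage is $w(K) := f(K) - K f'(K) = (1-\alpha)K^\alpha$. An \emph{equilibrium} from $\mu_0$ is a positive sequence $\{K_t\}$ such that, at prices $R_t = f'(K_t)$ and $w_t = w(K_t)$, the optimal plan satisfies $\EE k_t = K_t$ for all $t$. We write $\mu_t$ for the distribution of $k_t$. The equilibrium is \emph{stationary} if $\mu_t$ is constant. The continuation of an equilibrium from date $t$ is an equilibrium from $\mu_t$.

\subsection{Key Conditions}

The following assumption is maintained throughout.

\begin{assumption}
\label{a:e}
The sequence $\{e_t\}$ is {\sc iid}, positive and nondegenerate, with $\EE e_t = 1$ and $\EE [1/e_t] < \infty$.
\end{assumption}

The moment conditions are those of \citet{mst}, specialized to logarithmic utility. Shocks can be discrete or continuous. Both $e_t$ and $k_0$ can have Pareto tails.

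\begin{example}
\citet{aiyagari} sets $\alpha = 0.36$, $\beta = 0.96$ and $\delta = 0.08$, and prohibits borrowing. His specifications with unit risk aversion and no serial correlation are covered, whether or not the lognormal shock is discretized.
\end{example}

\begin{remark}
Permanent differences in skill can be added. Let the endowment be $\xi e_t$, where $\xi>0$ has mean one and $(\xi,k_0)$ is independent of $\{e_t\}$. Household $(\xi, k_0)$ behaves as $\xi$ copies of household $(1, k_0/\xi)$. Capital and prices therefore evolve as in our economy, with $\mu_0$ equal to the $\xi$-weighted distribution of $k_0/\xi$.
\end{remark}

For $\gamma \in (0,1)$, let $K_\gamma$ solve $\gamma f'(K_\gamma) = 1$. Thus $K_\beta$ is the modified golden rule capital stock.

\subsection{Existence}

\begin{theorem}[Existence]
\label{t:exist}
An equilibrium exists from every $\mu_0$. There is a stationary equilibrium $\mu^*$, and its mean satisfies $K^* > K_\beta$.
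\end{theorem}

Versions of this theorem appear in the papers cited above. We include a short proof because our shocks and initial distributions can be unbounded.

\section{Stability and Uniqueness}
\label{s:main}

This section contains the main results. Let $\dist(\mu,\nu)$ be the Wasserstein distance, which is the least value of $\EE|k - k'|$ over pairs with $k \sim \mu$ and $k' \sim \nu$.

\subsection{Global Stability}

\begin{theorem}[Global geometric stability]
\label{t:stab}
There is an $r < 1$, depending only on $\alpha$, $\beta$, $\delta$ and the distribution of $e_t$, with the following property. For each $K_0>0$ there is an $M < \infty$ such that, for every $\mu_0$ with mean $K_0$ and every equilibrium from $\mu_0$,
\[
    |K_t - K^*| \leq \dist(\mu_t, \mu^*) \leq M r^t \qquad \text{for all } t \geq 0 .
\]
\end{theorem}

The theorem does not select among equilibria and imposes no terminal condition. It holds whether the stationary net interest rate is positive, zero or negative. The bound depends on $\mu_0$ only through its mean, so it is uniform over all degrees of initial inequality.

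It follows that $\mu^*$ is the only stationary equilibrium and that no other periodic equilibrium exists. Moreover, the Lorenz curves of $\mu_t$ and $\mu^*$ differ by at most $2\dist(\mu_t,\mu^*)/K^*$. Hence top wealth shares and the Gini coefficient also converge geometrically.

\subsection{Uniqueness}

Let $\mathscr P$ be the set of distributions on $[0,\infty)$ with finite mean at least $K_\beta$. If $\delta = 1$, let $\mathscr P$ instead contain all distributions with finite positive mean.

\begin{theorem}[Uniqueness]
\label{t:uniq}
From each $\mu_0 \in \mathscr P$ there is exactly one equilibrium.
\end{theorem}

Because $K^* > K_\beta$, the set $\mathscr P$ contains a neighborhood of $\mu^*$. By Theorem~\ref{t:stab}, every equilibrium enters $\mathscr P$ by a date that depends only on $K_0$. We do not prove uniqueness when $\delta<1$ and $K_0 < K_\beta$, although all equilibria from such initial conditions converge.

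\begin{corollary}[Recursive equilibrium]
\label{c:rec}
There is a continuous map $\Gamma \colon \mathscr P \to \mathscr P$ such that the equilibrium from each $\mu_0 \in \mathscr P$ obeys $\mu_{t+1} = \Gamma(\mu_t)$. Its unique fixed point $\mu^*$ is globally attracting.
\end{corollary}

Thus the wealth distribution alone is a sufficient state on $\mathscr P$. The recursive representations in \citet{miao} and \citet{cao}, which apply to more general economies, use additional state variables.

\section{A Maximum Principle for Wages}
\label{s:mp}

This section states the two propositions from which the main results follow.

\subsection{Present Values}

Fix any $p_0 > 0$ and set $p_{t+1} = p_t/R_{t+1}$. Define
\[
    W_t = p_t w_t, \qquad x_t = p_t c_t, \qquad b_t = p_t R_t k_t, \qquad m_t = b_t + W_t e_t .
\]
Since $\log c_t = \log x_t - \log p_t$, problem \eqref{eq:hh} becomes
\begin{equation}
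\label{eq:pv}
    \max \, \EE \sum_{t=0}^\infty \beta^t \log x_t
    \quad \text{s.t.} \quad x_t + b_{t+1} = b_t + W_t e_t, \quad b_{t+1} \geq 0 .
\end{equation}
Prices now enter only through $\{W_t\}$. Let $X_t = \EE x_t$, $B_t = \EE b_t$ and $g_t = W_{t+1}/W_t$. On the side of firms, let
\[
    \theta(K) := \frac{Kf'(K)}{w(K)} = \frac{\alpha + (1-\delta)K^{1-\alpha}}{1-\alpha}
    \quad \text{and} \quad
    \Omega(K) := \frac{w(K)}{f'(K)} .
\]
The function $\theta$ is nondecreasing, and $\Omega$ is an increasing bijection of $(0,\infty)$ with elasticity greater than $\alpha$. In equilibrium,
\begin{equation}
\label{eq:id}
    B_t = \theta(K_t) W_t, \qquad
    W_{t+1} = p_t\, \Omega(K_{t+1}), \qquad
    g_t = \Omega(K_{t+1})/w(K_t).
\end{equation}

\subsection{Impatience in Equilibrium}

The inequality $g_t \geq \beta$ says that $\beta R_{t+1}$ does not exceed wage growth. Impatience conditions of this kind are normally assumed. Here one can be derived.

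\begin{proposition}[Impatience]
\label{p:imp}
\begin{enumerate}
\item If $\mu_0 \in \mathscr P$, then every equilibrium has $\mu_t \in \mathscr P$ and $g_t \geq \beta$ for all $t$.
\item There are a compact interval $J \subset (0,\infty)$ and a $\gamma \in (\beta, 1)$, depending only on primitives, such that every equilibrium has $K_t \in J$ and $g_t \geq \gamma$ for all $t \geq T_0$. The date $T_0$ depends only on primitives and $K_0$.
\end{enumerate}
\end{proposition}

Given a compact interval $J \subset (0,\infty)$, $\gamma \in (\beta,1)$ and $C_0 \geq 1$, we call an equilibrium \emph{regular} if
\[
    K_t \in J, \qquad g_t \geq \beta \qquad \text{and} \qquad C_0 W_t \geq \gamma^{t-s} W_s \qquad \text{for all } 0 \leq s \leq t .
\]
We set $\rho := \beta/\gamma \in (\beta, 1)$.

\subsection{Comparing Two Equilibria}

Take two regular equilibria, marking the second with a tilde. Suppose that the cumulated difference $\sum_{s \leq t} (\tilde W_s - W_s)$ is largest at date $t$. Then the second economy has paid more over every span of dates ending at $t$, and will pay less over every span starting at $t+1$. Its households respond by carrying more wealth into $t+1$. Its firms face a higher price of capital goods and a lower wage, so their demand for capital is lower in value. These responses are compatible only if $\tilde W_{t+1} = W_{t+1}$, so that the maximum persists.

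The next result is a quantitative form of this argument. It also allows one wage path to be tilted by a sequence $\{\phi_t\}$, which will serve as a barrier. We write $\Delta \phi_s = \phi_s - \phi_{s-1}$.

\begin{proposition}[Maximum principle]
\label{p:mp}
There is a constant $C$, depending only on primitives and $(J,\gamma,C_0)$, with the following property. Take two regular equilibria, with any $p_0, \tilde p_0 > 0$, and any positive sequence $\{\phi_t\}$. Let
\[
    d_t = \tilde W_t - \phi_t W_t, \qquad D_t = \sum_{s=0}^t d_s, \qquad D_{-1} = 0, \qquad W_{-1} = W_0 .
\]
Then, for all $0 \leq t < N$,
\begin{equation}
\label{eq:mp}
    \phi_t - \frac{\tilde W_{t+1}}{W_{t+1}} \leq C \left( \cE + \rho^{N-t} \phi_t \right),
\end{equation}
where
\[
    \cE = \sum_{s=-1}^N \rho^{|s-t|} \frac{(D_s - D_t)^+}{\max\{W_s, W_t\}}
    + \sum_{s=1}^N \rho^{|s-t|} (\Delta \phi_s)^+ + \rho^t \iota
\]
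and $\iota = \phi_0$. If $\tilde \mu_0 = \mu_0$ and $\tilde p_0 = p_0$, one may take $\iota = (\phi_0 - 1)^+$.
\end{proposition}

Letting $N \to \infty$ removes the last term of \eqref{eq:mp}. We refer to this as the case $N=\infty$.

Independence of income shocks enters through the response of households. Interchanging $e_s$ and $e_{s+1}$ leaves their joint distribution unchanged. When $g_s \geq \beta$, the household that draws the better shock first is richer at $s$ and poorer at $s+1$. This yields the required ordering of the effects of $W_s$ and $W_{s+1}$ on saving.

\section{Applications: Policy Transitions and Aggregate Shocks}
\label{s:app}

Consider first an economy at its stationary equilibrium that undergoes an unanticipated permanent change. Initial capital exceeds $K_\beta$, and $K_\beta$ does not depend on the distribution of $e_t$. Hence Theorems~\ref{t:stab} and \ref{t:uniq} give a unique transition, converging geometrically to the new steady state, after any change in income risk that preserves Assumption~\ref{a:e}. One example is a labor income tax at rate $\tau \in (0,1)$ with a lump sum rebate, which replaces $e_t$ by $(1-\tau)e_t + \tau$. The same conclusion holds after any redistribution of capital that is independent of current and future shocks, and after any fall in $\beta$ or rise in $\delta$.

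Next, let $\delta = 1$ and let output be $Z_t K_t^\alpha$, where $\{Z_t\}$ is a positive process independent of the households' shocks and initial capital. Plans can now depend on the history of $Z_t$, and markets must clear after each history. This is an economy of the kind studied by \citet{ks}.

\begin{proposition}[Asymptotic aggregation]
\label{p:ks}
From every $\mu_0$, this economy has an equilibrium in which the distribution of $k_t/K_t$ is nonrandom and converges geometrically, and
\[
    \left| \log K_{t+1} - \log \sigma^* - \log Z_t - \alpha \log K_t \right| \leq M r^t
\]
on every history. Here $\sigma^* = K^*/f(K^*)$ and $M$ is a constant.
\end{proposition}

In this equilibrium the log-linear forecasting rule of \citet{ks} becomes exact in the long run. We do not claim uniqueness when aggregate shocks are present.

\section{Conclusion}
\label{s:c}

With logarithmic utility and {\sc iid} income risk, the stationary equilibrium of the Aiyagari model attracts every equilibrium path at a geometric rate. The path is unique once capital reaches the modified golden rule level. The argument uses logarithmic utility to remove interest rates from the household problem, and independence to exchange consecutive shocks. It does not extend as it stands to persistent income or to the stochastic returns and discount factors of \citet{mst}. Finding conditions for stability in those settings, and settling uniqueness from low initial capital, are natural next steps.

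\appendix

\section{Preliminaries}
\label{s:prelim}

We first solve \eqref{eq:pv} for an arbitrary positive sequence $\{W_t\}$ and integrable $b_0 \geq 0$. For a positive random variable $Y$, let $H(Y) = 1/\EE[1/Y]$. This harmonic mean is monotone, homogeneous and, by Minkowski's inequality, concave. Hence $H(Y + c) \geq H(Y) + c$ for constants $c \geq 0$. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:cs}
    H(\tilde Y) \leq H(Y)^2 \, \EE[\tilde Y / Y^2] .
\end{equation}

Let $\cC$ be the set of concave functions $x \colon [0,\infty) \to [0,\infty)$ such that $x(m) \leq m$ and $x(m) - (1-\beta)m$ is nondecreasing. Their slopes lie in $[1-\beta, 1]$. The formula
\[
    \md(x, \tilde x) = \sup_{m > 0} \frac{|x(m) - \tilde x(m)|}{\max\{x(m), \tilde x(m)\}}
    = 1 - \exp\Big(-\sup_{m>0} \big|\log x(m) - \log \tilde x(m)\big|\Big)
\]
defines a complete metric on $\cC$, bounded by $\beta$.

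Given $x \in \cC$ and $W>0$, put $F(b) = H(x(b + We))/\beta$, where $e$ is distributed as $e_t$. This function is positive, continuous and concave on $[0,\infty)$, with slopes at least $(1-\beta)/\beta$. Let $S(m) = 0$ for $m \leq F(0)$, and otherwise let $S(m)$ be the $b$ that solves $b + F(b) = m$. Then $S$ is convex with slopes in $[0,\beta]$, so $(T_W x)(m) := m - S(m)$ belongs to $\cC$. The value $y = (T_W x)(m)$ satisfies the Euler condition
\begin{equation}
\label{eq:euler}
    y \leq F(m - y), \quad \text{with equality if } y < m .
\end{equation}

\begin{lemma}
\label{l:hh}
There is a unique sequence $\{x_t(\cdot)\} \subset \cC$ with $x_t = T_{W_{t+1}} x_{t+1}$, and $x_t(m_t)$ is the unique optimal plan. Scaling all wages by $c>0$ replaces $x_t(m)$ by $c\,x_t(m/c)$. For two wage sequences,
\begin{equation}
\label{eq:cont}
    \md(x_t, \tilde x_t) \leq \sum_{s > t} \beta^{s-t} \frac{|W_s - \tilde W_s|}{\max\{W_s, \tilde W_s\}} .
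\end{equation}
If $W_s = \tilde W_s$ for $t < s \leq N$, then also $\md(x_t, \tilde x_t) \leq \beta^{N-t}$.
\end{lemma}

\begin{proof}
Let $F$ and $\tilde F$ be built from $(x, W)$ and $(\tilde x, \tilde W)$, and suppose that $F \geq (1-\epsilon)\tilde F$. If $y := (T_W x)(m)$ is less than $\tilde y := (T_{\tilde W}\tilde x)(m)$, then \eqref{eq:euler} gives
\[
    y = F(m-y) \geq F(m - \tilde y) + \tfrac{1-\beta}{\beta}(\tilde y - y)
    \geq (1-\epsilon)\tilde y + \tfrac{1-\beta}{\beta}(\tilde y - y) ,
\]
so $\tilde y - y \leq \beta \epsilon \tilde y$. If $W = \tilde W$, we can take $\epsilon = \md(x,\tilde x)$. If $x = \tilde x$, concavity lets us take $\epsilon = |W - \tilde W|/\max\{W, \tilde W\}$. Thus each $T_W$ is a contraction of modulus $\beta$. Existence and uniqueness of $\{x_t(\cdot)\}$, the scaling property and both bounds follow by iteration.

For optimality, let $\{\tilde x_t, \tilde b_t\}$ be any feasible plan. Summation by parts gives
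\begin{align*}
    \EE \sum_{t=0}^T \beta^t \frac{\tilde x_t - x_t}{x_t}
    &= \sum_{t=0}^{T-1} \beta^t \, \EE \Big[ \Big(\frac{1}{x_t} - \beta \EE_t \frac{1}{x_{t+1}}\Big)(b_{t+1} - \tilde b_{t+1}) \Big] \\
    &\quad + \beta^T \EE \frac{b_{T+1} - \tilde b_{T+1}}{x_T} .
\end{align*}
All terms are integrable because $x_t \geq (1-\beta) W_t e_t$. The first sum on the right is nonpositive by \eqref{eq:euler}, and the last term is at most $\beta^T/(1-\beta)$. Since $\log \tilde x - \log x \leq (\tilde x - x)/x$, strictly unless $\tilde x = x$, the plan $\{x_t\}$ is optimal and no other plan is.
\end{proof}

By \eqref{eq:cont}, each $b_t$ is continuous in $L^1$ with respect to pointwise convergence of wages and $L^1$ convergence of $b_0$.

\begin{lemma}
\label{l:prec}
We have $B_{t+1} \leq \beta (B_t + W_t)$ and $\beta X_t \leq X_{t+1}$. For each $L<\infty$ there is an $\eta \in (0,1)$, depending only on $L$ and primitives, such that $\beta X_t \leq (1-\eta) X_{t+1}$ whenever $B_{t+1} \leq L W_{t+1}$.
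\end{lemma}

\begin{proof}
The first claim holds because $x_t \geq (1-\beta)m_t$. For the others, condition on date $t$ and write $u = b_{t+1}/W_{t+1}$. Let $Y$ and $Y'$ be the values of $x_{t+1}$ at independent shocks $e$ and $e'$. Then
\[
    \frac{\EE Y}{H(Y)} - 1 = \frac12 \EE \frac{(Y - Y')^2}{Y Y'}
    \geq \frac{(1-\beta)^2}{2} \EE \frac{(e - e')^2}{(u+e)(u+e')} =: \zeta(u),
\]
where $\zeta$ is positive and decreasing. Also $H(Y) \geq \beta x_t$ and $H(Y) \geq (1-\beta) H(e) W_{t+1}$. Hence
\[
    \EE_t x_{t+1} - \beta x_t \geq (1-\beta) H(e) \zeta(u) W_{t+1} > 0 .
\]
If $B_{t+1} \leq L W_{t+1}$, then $u \leq 2L$ with probability at least $1/2$, and $X_{t+1} \leq (1+L) W_{t+1}$. Taking expectations completes the proof.
\end{proof}

\section{Proof of Section \ref{s:model} Results}

Write $\sigma_t = K_{t+1}/f(K_t)$ and $\underline\sigma = \alpha\beta/(1+\alpha\beta)$.

\begin{lemma}
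\label{l:sav}
Let prices be generated by a positive sequence $\{K_t\}$. If $\EE k_t = K_t$ and $\EE k_{t+1} \leq K_{t+1}$, then $\sigma_t \geq \underline\sigma$. In every equilibrium, $\underline\sigma \leq \sigma_t \leq \beta$.
\end{lemma}

\begin{proof}
Let $I = p_t f(K_t) = B_t + W_t$. Then $B_{t+1} \leq \sigma_t I$ and $W_{t+1} = \sigma_t I/\theta(K_{t+1}) \leq \sigma_t I (1-\alpha)/\alpha$. By Lemma~\ref{l:prec},
\[
    \beta(1-\sigma_t) I \leq \beta X_t \leq X_{t+1} \leq B_{t+1} + W_{t+1} \leq \sigma_t I/\alpha .
\]
This gives $\sigma_t \geq \underline\sigma$. In equilibrium, $\sigma_t = B_{t+1}/I \leq \beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
Each sequence $\{\sigma_t\}$ with values in $[\underline\sigma/2, \beta]$ generates $\{K_t\}$, prices and an optimal plan. Map it to the sequence $\max\{B_{t+1}/(B_t + W_t), \, \underline\sigma/2\}$. This is a continuous self-map of a compact convex set in the product topology, so it has a fixed point by the Schauder--Tychonoff theorem. At the fixed point, $\EE k_t = K_t$ implies $\EE k_{t+1} \leq K_{t+1}$. Then $\sigma_t \geq \underline\sigma$ by Lemma~\ref{l:sav}, so the first term attains the maximum and $\EE k_{t+1} = K_{t+1}$. By induction we have an equilibrium.

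Now take $g > \beta$ with $(1-\delta) g < 1$, and let $K(g)$ solve $f'(K) = 1/g$. Constant capital $K(g)$ gives $W_t = g^t W_0$. By scaling, $u_t = b_t/W_t$ obeys $u_{t+1} = S_g(u_t + e_t)/g$ for a fixed saving function $S_g$ with slopes in $[0,\beta]$. The induced map on distributions with finite mean is a contraction of modulus $\beta/g$ for $\dist$, and is continuous in $g$ by \eqref{eq:cont}. Its fixed point therefore has a mean $U(g) \leq \beta/(g - \beta)$ that is continuous in $g$. We obtain a stationary equilibrium if $U(g) = \theta(K(g))$.

For $g$ near the upper end of its range, $U(g) < \theta(K(g))$. Indeed, $\theta(K(g)) \to \infty$ if $\delta<1$, while $U(g) \to 0$ if $\delta = 1$. For $g$ near $\beta$, $U(g) > \theta(K(g))$. Otherwise Lemma~\ref{l:prec}, with $L = \theta(K_\beta) + 1$, would give $g = X_{t+1}/X_t \geq \beta/(1-\eta)$. The intermediate value theorem yields a solution $g>\beta$, and $K^* = K(g) > K_\beta$.
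\end{proof}

\section{Proof of Section \ref{s:mp} Results}

\begin{lemma}
\label{l:phase}
Let $\gamma \in [\beta, 1)$ and suppose that an equilibrium has $X_{t+1} \geq \gamma X_t$ for all $t$.
\begin{enumerate}
\item If $K_t \geq K_\gamma$, then $K_{t+1} \geq K_\gamma$ and $g_t \geq \gamma$.
\item If $K_t \leq K_\gamma$, then $K_{t+1} \geq (1-\delta) K_t + \delta K_\gamma^{1-\alpha} K_t^\alpha$.
\item If $\delta = 1$, then $g_t \geq \gamma$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $h$ by $\Omega(h(K)) = \gamma w(K)$. It is increasing, has elasticity below one and fixes $K_\gamma$. Hence $h(K)$ lies between $K$ and $K_\gamma$. Set
\[
    \chi_t = \frac{X_t}{W_t} = \frac{f(K_t) - K_{t+1}}{w(K_t)}, \qquad
    \chi(K) = \frac{f(K) - h(K)}{w(K)} = 1 + \theta(K) - \gamma\, \theta(h(K)) .
\]
By \eqref{eq:id}, the conditions $g_t < \gamma$, $K_{t+1} < h(K_t)$ and $\chi_t > \chi(K_t)$ are equivalent. By hypothesis, $g_t \chi_{t+1} \geq \gamma \chi_t$.

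For $K \geq K_\gamma$, the derivative of $\chi$ with respect to $\log K$ is at least $(1-\delta)(K^{1-\alpha} - \gamma h(K)^{1-\alpha}) \geq 0$. For $K \leq K_\gamma$, we have $\chi(K) \leq 1 + (1-\gamma)\theta(K) \leq \chi(K_\gamma)$. So $\bar\chi(K) := \chi(\max\{K, K_\gamma\})$ is nondecreasing and $\bar\chi \geq \chi$.

We claim that $\chi_t \leq \bar\chi(K_t)$ for all $t$. If this fails at $t$, then $g_t < \gamma$ and $K_{t+1} < \max\{K_t, K_\gamma\}$. Hence $\chi_{t+1} > \chi_t$ and $\bar\chi(K_{t+1}) \leq \bar\chi(K_t)$. By induction, from $t$ onward $\chi_s$ increases, $g_s<\gamma$, and $\chi_s - \chi(K_s)$ is bounded below by a positive constant. By Lemma~\ref{l:sav}, $K_s$ stays in a compact subset of $(0,\infty)$, so $\chi_s$ is bounded and $\chi_s/\chi_{s+1} \to 1$. Since $\gamma > g_s \geq \gamma \chi_s/\chi_{s+1}$, we get $g_s \to \gamma$. But then $K_{s+1} - h(K_s) \to 0$ and $\chi_s - \chi(K_s) \to 0$, a contradiction.

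Part (1) follows because $\bar\chi = \chi$ on $[K_\gamma,\infty)$. Part (3) follows because $\chi$ is constant when $\delta = 1$. For part (2), the claim gives
\[
    K_{t+1} \geq f(K_t) - \chi(K_\gamma) w(K_t) = (1-\delta) K_t + c K_t^\alpha
\]
for a constant $c$. The right side equals $K_\gamma$ when $K_t = K_\gamma$, so $c = \delta K_\gamma^{1-\alpha}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:imp}]
Part (1) is Lemma~\ref{l:phase} with $\gamma = \beta$. For part (2), $K_t$ lies between the iterates of $\underline\sigma f$ and $\beta f$ started at $K_0$. These converge to positive limits that do not depend on $K_0$. So $K_t$ lies in a fixed compact interval $J$ after a date determined by $K_0$. From then on, Lemma~\ref{l:prec} with $L = \max_J \theta$ gives $X_{t+1} \geq \gamma' X_t$ for a fixed $\gamma' \in (\beta,1)$.

Choose $\gamma \in (\beta, \gamma')$, so that $K_\gamma < K_{\gamma'}$. By Lemma~\ref{l:phase} applied with $\gamma'$, the sequence $\min\{K_t, K_{\gamma'}\}$ dominates the iterates of an increasing map that converge to $K_{\gamma'}$. Hence $K_t \geq K_\gamma$ after a fixed number of further periods. Part (1) of that lemma, applied with $\gamma$, then gives $g_t \geq \gamma$.
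\end{proof}

We next bound aggregate saving under one wage path by a linear function built from another. Fix a reference path $\{W_t\}$ and its optimal plan. Let $\kappa_n$ be the left derivative of $x_n(\cdot)$ at $m_n$. It is nonincreasing in $m_n$, lies in $[1-\beta,1]$, satisfies $\kappa_n m_n \leq x_n$, and equals one exactly when $b_{n+1} = 0$. Define
\[
    \Pi_{n,t} = \prod_{j=n}^t (1-\kappa_j) \leq \beta^{t-n+1},
    \qquad
    L_n[Y] = \beta (1-\kappa_n) x_n^2 \, \EE_n [ Y / x_{n+1}^2 ] ,
\]
with $\Pi_{t+1,t} = 1$ and $L_n[Y] = 0$ when $\kappa_n = 1$. The Euler equation and its left derivative give
\begin{equation}
\label{eq:L}
    L_n[x_{n+1}] = (1-\kappa_n) x_n \leq \beta x_n,
    \qquad
    L_n[\kappa_{n+1}] = \kappa_n \ \text{ if } \kappa_n < 1 .
\end{equation}
Differentiation under the expectation is valid because $x_{n+1} \geq (1-\beta) b_{n+1} > 0$ when $\kappa_n<1$.

\begin{lemma}
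\label{l:row}
Suppose that $W_{s+1} \geq \beta W_s$ for all $s$, and fix $t \geq 0$. There are numbers $\{A_s\}_{s \geq 0}$ such that
\begin{align}
    & 0 \leq A_0 \leq \dots \leq A_t, \qquad A_0 = \EE[e_0 \Pi_{0,t}], \qquad A_s \leq \beta^{t-s} \quad (s \leq t), \label{eq:past} \\
    & A_{t+1} \leq A_{t+2} \leq \dots \leq 0, \qquad |A_s| W_s \leq \beta^{s-t} X_t/(1-\beta) \quad (s > t). \label{eq:fut}
\end{align}
For each $N>t$ there is an $\bar A$ with $0 \leq \bar A \leq \beta^{N-t} X_t/(1-\beta)$ and
\begin{equation}
\label{eq:eq}
    B_{t+1} = \EE[\Pi_{0,t} b_0] + \sum_{s=0}^N A_s W_s - \bar A .
\end{equation}
Moreover, for any $c>0$, any positive path $\{\tilde W_s\}$ and any integrable $\tilde b_0 \geq 0$ with $(b_0,\tilde b_0)$ independent of the shocks, the corresponding optimal plan satisfies
\begin{equation}
\label{eq:ineq}
    \tilde B_{t+1} \geq \EE[\Pi_{0,t} \tilde b_0] + \sum_{s=0}^N A_s \tilde W_s - c \bar A - \frac{\beta^{N-t}}{1-\beta} \tilde X_t .
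\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: a tangent to the consumption function.} Define
\[
    z_n^{n+1} = L_n[\kappa_{n+1} e_{n+1}], \quad
    z_n^s = L_n[z_{n+1}^s] \ \ (s > n+1), \quad
    \bar z_N = x_N - \kappa_N m_N, \quad
    \bar z_n = L_n[\bar z_{n+1}] .
\]
These are nonnegative functions of $m_n$. Since $\kappa_s W_s e_s \leq x_s$, \eqref{eq:L} gives
\begin{equation}
\label{eq:zb}
    z_n^s W_s \leq \beta^{s-n} x_n \qquad \text{and} \qquad \bar z_n \leq \beta^{N-n} x_n .
\end{equation}
Let $\hat x_n(\cdot)$ be the policy for the path equal to $\tilde W_s$ for $s \leq N$ and to $c W_s$ for $s > N$. We claim that
\begin{equation}
\label{eq:tan}
    \hat x_n(m) \leq \kappa_n m + \sum_{n < s \leq N} z_n^s \tilde W_s + c \bar z_n
    \qquad (m>0, \ n \leq N),
\end{equation}
with equality if $\tilde W = W$, $c=1$ and $m = m_n$.

At $n = N$ this holds by concavity, since $\hat x_N(m) = c\,x_N(m/c)$. Assume it at $n+1$. If $\kappa_n = 1$, it is trivial at $n$. Otherwise $H(x_{n+1}) = \beta x_n$, conditional on date $n$. With $y = \hat x_n(m)$, \eqref{eq:euler}, \eqref{eq:cs} and \eqref{eq:L} give
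\[
    (1-\kappa_n) y \leq L_n \big[ \hat x_{n+1}(m - y + \tilde W_{n+1} e_{n+1}) \big]
    \leq \kappa_n (m - y) + \sum_{n<s \leq N} z_n^s \tilde W_s + c \bar z_n .
\]
This is \eqref{eq:tan}. Each inequality is an equality in the stated case.

\textbf{Step 2: aggregation.} Drive both plans by the same shocks. Lemma~\ref{l:hh} gives $\tilde x_n \leq \hat x_n(\tilde m_n) + \beta^{N-n} \tilde x_n$. Hence
\[
    \tilde b_{n+1} \geq (1-\kappa_n)(\tilde b_n + \tilde W_n e_n) - \sum_{n<s \leq N} z_n^s \tilde W_s - c \bar z_n - \beta^{N-n} \tilde x_n .
\]
Iterate over $n \leq t$, take expectations, and use $\tilde X_n \leq \beta^{n-t} \tilde X_t$. This yields \eqref{eq:ineq} with
\[
    A_s = \mathbf 1\{s \leq t\}\, \EE[e_s \Pi_{s,t}] - \sum_{n=0}^{\min\{t, s-1\}} \EE[z_n^s \Pi_{n+1,t}],
    \qquad
    \bar A = \sum_{n=0}^t \EE[\bar z_n \Pi_{n+1,t}] .
\]
The equality case of \eqref{eq:tan} gives \eqref{eq:eq}. The bounds on $A_s$ and $\bar A$ follow from \eqref{eq:zb} and $X_n \leq \beta^{n-t} X_t$. It remains to prove monotonicity.

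\textbf{Step 3: exchanging two shocks.} Condition on $b_s$. Let $m_s^\circ$ and $m_{s+1}^\circ$ be the values of $m_s$ and $m_{s+1}$ after $e_s$ and $e_{s+1}$ are interchanged. On $\{e_s > e_{s+1}\}$ we have $m_s \geq m_s^\circ$. Saving has slope at most $\beta$, so on the same event
\[
    m_{s+1} - m_{s+1}^\circ \leq (\beta W_s - W_{s+1})(e_s - e_{s+1}) \leq 0 .
\]
Let $\psi_1 \geq 0$ be nondecreasing and $\psi_2 \geq 0$ be nonincreasing. Pairing each outcome with its interchange shows that
\begin{equation}
\label{eq:ex}
    \EE[\psi_1(m_s) \psi_2(m_{s+1}) (e_s - e_{s+1}) \mid b_s] \geq 0
\end{equation}
whenever $\psi_1(m_s)\psi_2(m_{s+1})(e_s + e_{s+1})$ is integrable.

By \eqref{eq:L}, $\kappa_s e_s - z_s^{s+1} \geq L_s[\kappa_{s+1}(e_s - e_{s+1})]$. Let $\psi \geq 0$ be nondecreasing with $\psi(m_s) \leq 1 + x_s^2$. Applying \eqref{eq:ex} with $\psi_1 = (1-\kappa_s)\psi$ and $\psi_2 = \kappa_{s+1}/x_{s+1}^2$ gives
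\begin{equation}
\label{eq:ex2}
    \EE \big[ \psi(m_s) (\kappa_s e_s - z_s^{s+1})/x_s^2 \mid b_s \big] \geq 0 .
\end{equation}
Integrability holds because $\kappa_s e_s + z_s^{s+1}$ is at most a constant times $x_s$, and $x_s$ and $1/x_s$ are integrable.

\textbf{Step 4: monotonicity.} By \eqref{eq:ex2} with $\psi = 1$,
\[
    z_{s-1}^s - z_{s-1}^{s+1} = L_{s-1}[\kappa_s e_s - z_s^{s+1}] \geq 0 .
\]
Since each $L_n$ is positive, $z_n^s \geq z_n^{s+1}$ for all $n<s$. This proves the ordering in \eqref{eq:fut}. For $s<t$,
\begin{align*}
    A_{s+1} - A_s &= \EE[\Pi_{s+1,t}(e_{s+1} - e_s)] + \EE[\Pi_{s+1,t}(\kappa_s e_s - z_s^{s+1})] \\
    &\quad + \sum_{n<s} \EE[(z_n^s - z_n^{s+1}) \Pi_{n+1,t}] .
\end{align*}
The last sum is nonnegative. Future cash on hand is nondecreasing in current cash on hand, so $P(m_{s+1}) := \EE_{s+1} \Pi_{s+1,t}$ and $\bar P(m_s) := \EE_s \Pi_{s+1,t}$ are nondecreasing functions with values in $[0,1]$. The first term is nonnegative by \eqref{eq:ex} with $\psi_1 = 1$ and $\psi_2 = 1-P$. The second is nonnegative by \eqref{eq:ex2} with $\psi = \bar P x_s^2$.
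\end{proof}

From here on, $C$ denotes positive constants that depend only on primitives and $(J, \gamma, C_0)$. In a regular equilibrium, $g_t$, $B_t/W_t$, $X_t/W_t$ and $p_t/W_t$ lie in $[1/C, C]$, and
\begin{equation}
\label{eq:wt}
    \beta^{|t-s|} \max\{W_s, W_t\} \leq C \rho^{|t-s|} W_{\max\{s,t\}} .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:mp}]
If $0 \leq a_0 \leq \dots \leq a_t$ and $a_s \leq \beta^{t-s}$, then summation by parts, with $a_{-1} = 0$, and \eqref{eq:wt} give
\begin{equation}
\label{eq:abel}
    \sum_{s=0}^t a_s d_s = \sum_{s=0}^t (a_s - a_{s-1})(D_t - D_{s-1}) \geq - C W_t \cE .
\end{equation}

\textbf{Step 1: households.} Take $\tilde b_0 = b_0$ if $\tilde\mu_0 = \mu_0$ and $\tilde p_0 = p_0$. Set $c = \phi_N$ in \eqref{eq:ineq} and subtract $\phi_t$ times \eqref{eq:eq}. This gives
\begin{equation}
\label{eq:hs}
    \tilde B_{t+1} - \phi_t B_{t+1} \geq \sum_{s=0}^N A_s d_s + \EE[\Pi_{0,t}(\tilde b_0 - \phi_0 b_0)] - \sum_{n=1}^N V_n \Delta\phi_n - \frac{\beta^{N-t}}{1-\beta} \tilde X_t ,
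\end{equation}
where $V_n = \EE[\Pi_{0,t} b_0] + \sum_{s<n} A_s W_s$ for $n \leq t$, and $V_n = \bar A + \sum_{s=n}^N |A_s| W_s$ for $n>t$.

By Lemma~\ref{l:row} and \eqref{eq:wt}, $0 \leq V_n \leq C\rho^{|n-t|} W_t$. The expectation in \eqref{eq:hs} is at least $-\beta^t \iota B_0 \geq -C\rho^t \iota W_t$. The terms $A_s d_s$ with $s \leq t$ are covered by \eqref{eq:abel}. For the others, let $a_s = |A_s|$ for $t < s \leq N$ and $a_{N+1} = 0$. By \eqref{eq:fut} and \eqref{eq:wt},
\begin{equation}
\label{eq:abel2}
    \sum_{s=t+1}^N A_s d_s = \sum_{s=t+1}^N (a_s - a_{s+1})(D_t - D_s) \geq -C W_t \cE .
\end{equation}
Therefore
\begin{equation}
\label{eq:supply}
    \phi_t B_{t+1} - \tilde B_{t+1} \leq C W_t \cE + C \rho^{N-t} \tilde X_t .
\end{equation}

\textbf{Step 2: firms.} Let $q_n = (\tilde p_n - \phi_n p_n) f(\tilde K_n)$. We have $f(\tilde K_n) = \tilde R_n \tilde K_n + \tilde w_n$ and, by concavity, $f(\tilde K_n) \leq R_n \tilde K_n + w_n$. Hence
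\[
    q_0 \geq d_0 + (\tilde p_0 \tilde R_0 - \phi_0 p_0 R_0)\tilde K_0 \geq d_0 - C \iota W_0 ,
\]
and, for $n \geq 1$,
\[
    q_n \geq d_n + (\tilde p_{n-1} - \phi_n p_{n-1}) \tilde K_n
    \geq d_n + \tilde\sigma_{n-1} q_{n-1} - C W_n (\Delta\phi_n)^+ .
\]
Since $0 < \tilde\sigma_n \leq \beta$, the weights $a_s = \tilde\sigma_s \cdots \tilde\sigma_{t-1}$, with $a_t=1$, satisfy the hypotheses of \eqref{eq:abel}. Iterating and using \eqref{eq:wt} gives $q_t \geq -C W_t \cE$. That is,
\begin{equation}
\label{eq:price}
    \phi_t - \tilde p_t/p_t \leq C \cE .
\end{equation}

\textbf{Step 3: market clearing.} Let $v = \tilde W_{t+1}/W_{t+1}$. We may assume $v < \phi_t$. If $\tilde p_t/p_t < v$, then \eqref{eq:price} gives the result. Otherwise \eqref{eq:id} gives $\Omega(\tilde K_{t+1}) \leq \Omega(K_{t+1})$, so $\theta(\tilde K_{t+1}) \leq \theta(K_{t+1})$ and $\tilde B_{t+1} \leq v B_{t+1}$. The left side of \eqref{eq:supply} is then at least $(\phi_t - v) B_{t+1}$. Since $\tilde X_t \leq C \tilde W_{t+1} \leq C \phi_t W_{t+1}$, dividing by $B_{t+1}$ proves \eqref{eq:mp}.
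\end{proof}

\section{Proof of Section \ref{s:main} and Section \ref{s:app} Results}

We begin by using barriers to show that the ratio of two equilibrium wage paths cannot drift.

\begin{lemma}
\label{l:level}
Take two regular equilibria and let $v_t = \tilde W_t/W_t$, normalized so that $v_0 = 1$. Then $1/C \leq v_t \leq C$ for all $t$. Moreover, for $1 \leq i < j$,
\begin{equation}
\label{eq:level}
    |v_i - v_j| \leq C \Big( \rho^i + \sum_{s=1}^i \rho^{i-s} |\Delta v_s| + \sum_{s>j} \rho^{s-j} |\Delta v_s| \Big) .
\end{equation}
\end{lemma}

\begin{proof}
Let $C_1$ be the constant in \eqref{eq:mp}, and fix $n$ with $4 C_1 \rho^n/(1-\rho) \leq 1/2$. We claim that, for every $N>2n$,
\begin{equation}
\label{eq:claim}
    \max_{N-n \leq s \leq N} v_s \geq \tfrac14 \min_{0 \leq s \leq n} v_s .
\end{equation}
Suppose not. Let $\phi_0 = \frac12 \min_{s \leq n} v_s$, and let
\[
    \phi_t - \phi_{t+1} = 2 C_1 \phi_0 (\rho^t + \rho^{N-t}) \qquad (n \leq t < N-n),
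\]
with $\phi$ constant elsewhere. Then $\phi_0/2 \leq \phi_t \leq \phi_0$. So $d_s > 0$ for $s \leq n$ and $d_s<0$ for $N-n \leq s \leq N$. The maximum of $D_s$ over $-1 \leq s \leq N$ is therefore attained at some $t$ with $n \leq t < N-n$. At that date $v_{t+1} \leq \phi_{t+1}$ and $\cE = \rho^t \phi_0$. Now \eqref{eq:mp} gives $\phi_t - \phi_{t+1} \leq C_1\phi_0(\rho^t + \rho^{N-t})$, a contradiction.

Since $v_{s+1}/v_s \in [1/C, C]$, \eqref{eq:claim} implies $v_N \geq 1/C$ for all $N$. Interchanging the equilibria gives the upper bound.

For \eqref{eq:level}, let $\Sigma$ denote the expression in parentheses. Replacing $v$ by $1/v$ changes both sides by bounded factors, so we may assume $v_i > v_j$. Let $\ell = (v_i - v_j)/3$. Put $\phi_s = v_s$ for $s<i$ and for $s>j$. Let $\phi$ decrease from $\phi_i = v_i - \ell$ to $\phi_j = v_j + \ell$, with decrements proportional to $\rho^{t-i} + \rho^{j-t}$. Then
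\[
    \phi_t - \phi_{t+1} \geq \tfrac12 (1-\rho)\, \ell\, (\rho^{t-i} + \rho^{j-t}) \qquad (i \leq t<j).
\]
We have $d_i > 0 > d_j$, and $d_s = 0$ outside $[i,j]$. So $D$ attains its maximum at some $t$ with $i \leq t<j$, where $v_{t+1} \leq \phi_{t+1}$. Also $(\Delta\phi_s)^+ \leq |\Delta v_s|$ for $s \leq i$ and $s>j$, while $(\Delta\phi_s)^+ = 0$ otherwise. Thus \eqref{eq:mp} with $N = \infty$ gives $\phi_t - \phi_{t+1} \leq C(\rho^{t-i} + \rho^{j-t}) \Sigma$. Hence $\ell \leq C \Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stab}]
Before the date $T_0$ of Proposition~\ref{p:imp}, $\dist(\mu_t,\mu^*) \leq K_t + K^*$ is bounded in terms of $K_0$. We may therefore restart time at $T_0$. The given equilibrium, its shift by one period and the stationary equilibrium are then regular, with $C_0=1$ and with $J$ and $\gamma$ depending only on primitives. The same is true of all constants below.

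Let $g = 1/f'(K^*)$. Normalize $W_0 = 1$ and $W_t^* = g^t$, and put $v_t = W_t/g^t$. By Lemma~\ref{l:level}, $v_t \in [1/C, C]$.

\textbf{Step 1: a smoothed ratio.} Define
\[
    y_t = \frac{g-1}{g^{t+1}} \sum_{s=0}^t W_s \ \ (g>1), \qquad
    y_t = \frac{1-g}{g^{t+1}} \sum_{s>t} W_s \ \ (g<1), \qquad
    y_t = W_{t+1} \ \ (g=1).
\]
Then $y_t \in [1/C, C]$. For $t \geq 1$ we have $v_t = (g y_t - y_{t-1})/(g-1)$ if $g \neq 1$, and $v_t = y_{t-1}$ if $g=1$. So, for every $\lambda$,
\begin{equation}
\label{eq:vy}
    |v_t - \lambda| \leq C(|y_t - \lambda| + |y_{t-1} - \lambda|) .
\end{equation}
Let $\lambda$ lie in the closure of the range of $y$. If $g \neq 1$, consider the pair of wage paths $\{W_s\}$ and $\{\lambda g^s\}$. If $g=1$, consider $\{W_{s+1}\}$ and $\{W_s\}$. In either case these are wage paths of regular equilibria, both comparable to $g^s$. With $\phi \equiv 1$, their cumulated difference is
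\begin{equation}
\label{eq:Dy}
    D_t = c_1 + c_2\, g^t (y_t - \lambda) \qquad (t \geq 0),
\end{equation}
where $|c_1| \leq C$, and $c_2 = g/(g-1)$ if $g \neq 1$ and $c_2=1$ if $g=1$. Reversing the order of the pair reverses the sign of $D$.

Let $O_T = \sup_{s \geq T} y_s - \inf_{s \geq T} y_s$, which is nonincreasing in $T$. Define
\[
    G_0 = \max\{1, O_0\}, \qquad G_{T+1} = \max\{\rho^{1/2} G_T, \, O_{T+1}\} .
\]
Then $G_T$ is nonincreasing, $O_s \leq \rho^{-(T-s)/2} G_T$ for $s \leq T$, and $1 \leq \rho^{-T/2} G_T$. Hence
\begin{equation}
\label{eq:G}
    \rho^T + \sum_{s=0}^T \rho^{T-s} O_s \leq C G_T .
\end{equation}

\textbf{Step 2: near-extreme values persist.} Fix $T$, and let $\lambda$ be either $\lambda_1 := \sup_{s \geq T} y_s$ or $\lambda_2 := \inf_{s \geq T} y_s$. Order the pair in \eqref{eq:Dy} so that $D_s$ equals a constant minus $|c_2| g^s |y_s - \lambda|$ for $s \geq T$. For $t \geq T$ we then have
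\[
    (D_s - D_t)^+ \leq C g^t |y_t - \lambda| +
    \begin{cases}
        0 & \text{if } s \geq T, \\
        C g^s O_s & \text{if } 0 \leq s < T, \\
        C & \text{if } s = -1 .
    \end{cases}
\]
The left side of \eqref{eq:mp} is $D_t - D_{t+1}$ divided by a number comparable to $g^t$. So \eqref{eq:mp} with $N=\infty$ and \eqref{eq:G} give
\begin{equation}
\label{eq:prop}
    |y_{t+1} - \lambda| \leq C \big( |y_t - \lambda| + \rho^{t-T} G_T \big) \qquad (t \geq T).
\end{equation}

\textbf{Step 3: the oscillation contracts.} We show that there are $L \geq 1$ and $\eta \in (0,1)$ with
\begin{equation}
\label{eq:contr}
    O_{T+L} \leq (1-\eta) G_T \qquad \text{for all } T.
\end{equation}
Suppose that this fails at some $T$. Then $(1-\eta) G_T < \lambda_1 - \lambda_2 \leq G_T$, and there are dates $t_1, t_2 \geq T+L$ with $|y_{t_k} - \lambda_k| \leq \eta G_T$ for $k=1,2$. Let $\epsilon = \eta + \rho^L$ and take an integer $n \geq 1$. Write $C_n$ for constants that may also depend on $n$. By \eqref{eq:prop} and \eqref{eq:vy},
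\[
    |v_s - \lambda_k| \leq C_n \epsilon\, G_T \qquad \text{whenever } |s - i_k| \leq n, \text{ where } i_k := t_k + n + 1 .
\]
Apply \eqref{eq:level} to the dates $i_1$ and $i_2$, in increasing order. (If they coincide, the bound below is immediate.) Terms with $|s - i_k|<n$ contribute at most $C_n \epsilon G_T$. By \eqref{eq:vy}, $|\Delta v_s| \leq C O_{s-2}$ for $s \geq 2$. So the other terms with $s \geq T+2$ contribute at most $C\rho^n G_T$. By \eqref{eq:G}, so do the terms with $s \leq T+1$ and the term $\rho^i$. Hence
\[
    (1-\eta) G_T < \lambda_1 - \lambda_2 \leq (C_n \epsilon + C \rho^n) G_T .
\]
Choose $n$ so that $C\rho^n \leq 1/4$. Then choose $\eta \leq 1/4$ and $L$ so that $C_n \epsilon \leq 1/4$. These choices do not depend on $T$ and give a contradiction, which proves \eqref{eq:contr}.

It follows that $G_{T+2L} \leq \max\{\rho^{L/2}, 1-\eta\}\, G_T$, so $O_T \to 0$ geometrically. By \eqref{eq:vy}, there are $v_\infty \in (0,\infty)$ and $r_0<1$ such that
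\begin{equation}
\label{eq:vconv}
    |v_t - v_\infty| \leq C r_0^t \qquad \text{and} \qquad |g_t - g| \leq C r_0^t .
\end{equation}

\textbf{Step 4: capital and its distribution.} On $J$, the elasticity of $\Omega$ is at least some $\alpha' > \alpha$. By \eqref{eq:id},
\[
    \alpha' \, |\log (K_{t+1}/K^*)| \leq |\log (g_t/g)| + \alpha\, |\log (K_t/K^*)| .
\]
So $K_t \to K^*$ geometrically. Next, drive the given plan and the stationary plan by the same shocks, and let $u_t = b_t/W_t$ and $u_t^* = b_t^*/W_t^*$. Then
\[
    u_{t+1} = S_t(u_t + e_t)/g_t \qquad \text{and} \qquad u_{t+1}^* = S_g(u_t^* + e_t)/g ,
\]
where $S_t$ is the saving function for the wage path $\{W_s/W_t\}_{s>t}$. By \eqref{eq:cont} and \eqref{eq:vconv}, $|S_t(m) - S_g(m)| \leq C r_0^t m$. Since $\EE u_t = \theta(K_t) \leq C$,
\[
    \EE|u_{t+1} - u_{t+1}^*| \leq (\beta/g)\, \EE|u_t - u_t^*| + C r_0^t .
\]
As $g>\beta$, the left side tends to zero geometrically. Finally, $k_t = \Omega(K_t) u_t$ and $k_t^* = \Omega(K^*) u_t^*$, so $\dist(\mu_t,\mu^*) \leq C r^t$ for some $r<1$ that depends only on primitives.
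\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uniq}]
Take two equilibria from $\mu_0 \in \mathscr P$, with $p_0 = \tilde p_0 = 1$. By Proposition~\ref{p:imp}, both are regular once $J$ and $C_0$ are enlarged. By \eqref{eq:vconv}, $\tilde W_t/W_t$ converges. Label the equilibria so that the limit is at most one. Let $D_t = \sum_{s \leq t} (\tilde W_s - W_s)$, and note that $D_{-1} = D_0 = 0$.

We first show that $\sup_t D_t$ is attained. Suppose not. Let $C_1$ be the constant in \eqref{eq:mp}, and fix $n$ with $2 C_1 \rho^n < 1-\rho$. There is a date $j>n$ with $D_j > \max_{s \leq n} D_s$. For $\epsilon>0$, let
\[
    \phi_s = 1 + \epsilon \quad (s \leq n), \qquad \phi_s = 1 + \tfrac{\epsilon}{2}\big(1 + \rho^{s-n}\big) \quad (s \geq n),
\]
and let $D^\phi$ be the corresponding cumulated difference. It is eventually decreasing, so it attains its maximum at some $t$. For small $\epsilon$ we have $D_j^\phi > \max_{s \leq n} D_s^\phi$, and hence $t>n$. At this date $\tilde W_{t+1}/W_{t+1} \leq \phi_{t+1}$. Then \eqref{eq:mp}, with $N = \infty$ and $\iota = \epsilon$, gives
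\[
    \tfrac{\epsilon}{2}(1-\rho)\rho^{t-n} = \phi_t - \phi_{t+1} \leq C_1 \rho^t \epsilon .
\]
This contradicts the choice of $n$.

Now let $t \geq 0$ be the first date at which $D$ is maximal, and take $\phi \equiv 1$. At any maximizer $\cE = 0$, so \eqref{eq:mp} shows that the next date is also a maximizer. Hence $\tilde W_s = W_s$ for all $s>t$.

Suppose that $t \geq 1$. By \eqref{eq:price}, $\tilde p_t \geq p_t$, so \eqref{eq:id} gives $\tilde B_{t+1} \leq B_{t+1}$. On the other hand, combine \eqref{eq:hs} with the identities in \eqref{eq:abel} and \eqref{eq:abel2}, and let $N \to \infty$. This gives
\[
    \tilde B_{t+1} - B_{t+1} \geq A_t \min_{-1 \leq s<t} (D_t - D_s) ,
\]
where the minimum is positive. So $A_t = 0$. By \eqref{eq:past}, $A_s = 0$ for all $s \leq t$ and $\Pi_{0,t} = 0$ almost surely. Then \eqref{eq:eq} gives $B_{t+1} \leq 0$, which is impossible.

Hence $t=0$ and $\tilde W_s = W_s$ for all $s$. By \eqref{eq:id} and induction, $\tilde K_s = K_s$ for all $s$.
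\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rec}]
Let $\Gamma(\mu_0) = \mu_1$ along the unique equilibrium. It maps $\mathscr P$ into itself by Proposition~\ref{p:imp}. Continuations of equilibria are equilibria, so $\mu_{t+1} = \Gamma(\mu_t)$ for all $t$.

Let $\mu^n \to \mu$ in $\mathscr P$. The equilibrium saving rates lie in the compact set of sequences with values in $[\underline\sigma, \beta]$. By the continuity noted after Lemma~\ref{l:hh}, every limit point is an equilibrium from $\mu$. By uniqueness the saving rates converge, and hence $\Gamma(\mu^n) \to \Gamma(\mu)$. The last claim is Theorem~\ref{t:stab}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ks}]
Let $\{\sigma_t\}$ be the saving rates in the equilibrium from $\mu_0$ without aggregate shocks, and set $K_{t+1} = \sigma_t Z_t K_t^\alpha$. Normalize $W_0 = 1$ in both economies. Since $\delta = 1$, in both we have $W_{t+1}/W_t = \sigma_t/\alpha$ and $b_0 = \alpha k_0/((1-\alpha) K_0)$. Problem \eqref{eq:pv} is therefore the same in the two economies. The verification in Lemma~\ref{l:hh} remains valid for plans that depend on the history of $Z_t$, by independence.

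So the optimal $\{b_t\}$ is the same, and $B_{t+1} = \sigma_t (B_t + W_t)$ for all $t$. This is market clearing on every history. Finally, $k_t/K_t = b_t/B_t$ has the same distribution as without aggregate shocks. Theorem~\ref{t:stab} gives geometric convergence of this distribution and of $\log\sigma_t$ to $\log\sigma^*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Achdou et al.(2014)]{pde} Achdou, Y., F. J. Buera, J.-M. Lasry, P.-L. Lions and B. Moll (2014): ``Partial differential equation models in macroeconomics,'' \emph{Philosophical Transactions of the Royal Society A}, 372, 20130397.

\bibitem[Achdou et al.(2022)]{achdou} Achdou, Y., J. Han, J.-M. Lasry, P.-L. Lions and B. Moll (2022): ``Income and wealth distribution in macroeconomics: A continuous-time approach,'' \emph{Review of Economic Studies}, 89, 45--86.

\bibitem[A\c{c}{\i}kg\"oz(2018)]{acikgoz} A\c{c}{\i}kg\"oz, \"O. T. (2018): ``On the existence and uniqueness of stationary equilibrium in Bewley economies with production,'' \emph{Journal of Economic Theory}, 173, 18--55.

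\bibitem[Aiyagari(1994)]{aiyagari} Aiyagari, S. R. (1994): ``Uninsured idiosyncratic risk and aggregate saving,'' \emph{Quarterly Journal of Economics}, 109, 659--684.

\bibitem[Auclert et al.(2021)]{abrs} Auclert, A., B. Bard\'oczy, M. Rognlie and L. Straub (2021): ``Using the sequence-space Jacobian to solve and estimate heterogeneous-agent models,'' \emph{Econometrica}, 89, 2375--2408.

\bibitem[Auclert et al.(2025)]{ars} Auclert, A., M. Rognlie and L. Straub (2025): ``Determinacy and large-scale solutions in the sequence space,'' working paper.

\bibitem[Becker and Foias(1987)]{bf} Becker, R. A. and C. Foias (1987): ``A characterization of Ramsey equilibrium,'' \emph{Journal of Economic Theory}, 41, 173--184.

\bibitem[Bewley(1982)]{bewley} Bewley, T. (1982): ``An integration of equilibrium theory and turnpike theory,'' \emph{Journal of Mathematical Economics}, 10, 233--267.

\bibitem[Cao(2020)]{cao} Cao, D. (2020): ``Recursive equilibrium in Krusell and Smith (1998),'' \emph{Journal of Economic Theory}, 186, 104978.

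\bibitem[Carroll and Kimball(1996)]{ck} Carroll, C. D. and M. S. Kimball (1996): ``On the concavity of the consumption function,'' \emph{Econometrica}, 64, 981--992.

\bibitem[Coleman(1990)]{coleman} Coleman, W. J. (1990): ``Solving the stochastic growth model by policy-function iteration,'' \emph{Journal of Business and Economic Statistics}, 8, 27--29.

\bibitem[Gilbarg and Trudinger(2001)]{gt} Gilbarg, D. and N. S. Trudinger (2001): \emph{Elliptic Partial Differential Equations of Second Order}, Springer.

\bibitem[Huggett(1997)]{huggett} Huggett, M. (1997): ``The one-sector growth model with idiosyncratic shocks: Steady states and dynamics,'' \emph{Journal of Monetary Economics}, 39, 385--403.

\bibitem[Kamihigashi et al.(2026)]{kms} Kamihigashi, T., Q. Ma and J. Stachurski (2026): ``Monotone mixing and distribution dynamics,'' arXiv:2609.33900.

\bibitem[Kehoe et al.(1991)]{klmw} Kehoe, T. J., D. K. Levine, A. Mas-Colell and M. Woodford (1991): ``Gross substitutability in large-square economies,'' \emph{Journal of Economic Theory}, 54, 1--25.

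\bibitem[Krusell and Smith(1998)]{ks} Krusell, P. and A. A. Smith (1998): ``Income and wealth heterogeneity in the macroeconomy,'' \emph{Journal of Political Economy}, 106, 867--896.

\bibitem[Li and Stachurski(2014)]{ls} Li, H. and J. Stachurski (2014): ``Solving the income fluctuation problem with unbounded rewards,'' \emph{Journal of Economic Dynamics and Control}, 45, 353--365.

\bibitem[Light(2020)]{light} Light, B. (2020): ``Uniqueness of equilibrium in a Bewley--Aiyagari model,'' \emph{Economic Theory}, 69, 435--450.

\bibitem[Ma et al.(2020)]{mst} Ma, Q., J. Stachurski and A. A. Toda (2020): ``The income fluctuation problem and the evolution of wealth,'' \emph{Journal of Economic Theory}, 187, 105003.

\bibitem[Miao(2006)]{miao} Miao, J. (2006): ``Competitive equilibria of economies with a continuum of consumers and aggregate shocks,'' \emph{Journal of Economic Theory}, 128, 274--298.

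\bibitem[Ndiaye(2026)]{ndiaye} Ndiaye, A. (2026): ``Debt overhang versus liquidity: Equilibrium transitions in heterogeneous-agent economies,'' arXiv:2612.10055.

\bibitem[Pr\"ohl(2018)]{proehl} Pr\"ohl, E. (2018): ``Existence and uniqueness of recursive equilibria with aggregate and idiosyncratic risk,'' working paper.

\bibitem[Walsh(2026)]{walsh} Walsh, K. J. (2026): ``Proof of steady-state multiplicity in Aiyagari,'' arXiv:2609.03730.

\bibitem[Walsh and Young(2025)]{wy} Walsh, K. J. and E. R. Young (2025): ``Equilibrium multiplicity in Aiyagari and Krusell--Smith,'' working paper.

\end{thebibliography}

\end{document}
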